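\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\De}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Nh}{\mathcal{N}_h}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}

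\begin{document}

\title[Sharp rates for the planar infinity Laplacian]{Sharp rates for wide stencil methods for the infinity Laplace equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{65N06, 65N12, 65N15, 35J94, 35B35, 35D40.}
\keywords{Infinity Laplacian; Optimal Lipschitz extensions; Monotone schemes; Sharp error estimates; Finsler norms; Hodograph transform.}

\begin{abstract}
We determine, up to logarithms, the order of convergence of wide stencil finite difference methods for the infinity Laplace equation in simply connected planar domains. For Lipschitz data, and with no assumption on the solution, Oberman's scheme has error $\mathcal O(h^{2/3}|\log h|^{4/3})$, and no choice of stencil or weights improves on $h^{2/3}$. The sharp order is also found for H\"older data. These results follow from a stability theorem for the continuous problem: if two norms on the plane differ by $\xi$, their absolutely minimizing Lipschitz extensions differ by $\mathcal O(\xi|\log\xi|^4)$. The exponent one is optimal.
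\end{abstract}

\maketitle

\section{Introduction}

Two questions lead to this work. The first is numerical, and the second is the analytic problem behind it.

\subsection{Motivation: Computing optimal Lipschitz extensions}

A function is \emph{absolutely minimizing} if its Lipschitz constant on a subdomain cannot be lowered without changing its values on the boundary of that subdomain. Aronsson \cite{A67} linked this property to the problem
\begin{equation}\label{eq:pde}
  \De u\otimes\De u:\De^2u=0 \ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega,
\end{equation}
and Jensen \cite{J} proved that the absolutely minimizing extension of $g$ is the unique viscosity solution of \eqref{eq:pde}. The same function is the limit of the values of tug of war games \cite{PSSW}. In the plane it is used to interpolate images \cite{CMS}.

The classical discretization is due to Oberman \cite{O}; see also \cite{LG}. At each node of a grid of size $h$ one equates the steepest slopes of ascent and descent towards the nodes within distance $\ve$. The method converges when $\ve$ and $h/\ve$ tend to zero, but rates have been hard to obtain. For Lipschitz data, Smart \cite{S} proved the rate $h^{1/3}$ for a related scheme on uniform grids. Bungert, Calder and Roith \cite{BCR} obtained algebraic rates on general geometric graphs. Li and Salgado \cite{LS} introduced a two--scale method on unstructured meshes and proved, for \eqref{eq:pde}, the rate $h^{\alpha/(2\alpha+2)}$ for $C^{0,\alpha}$ data, which is $h^{1/4}$ in the Lipschitz case. Their planar experiments mostly converged faster than their theory predicts, and they left the gap open.

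On smooth functions, the error due to the finite set of directions is of order $(h/\ve)^2$. Solutions, however, are not smooth. In the plane their optimal interior regularity is $C^{1,1/3}$ \cite{X}, and at the boundary they are no better than the data. The proofs just cited regularize the solution and perturb it into a strict subsolution, and they retain only a fractional power of the consistency error. We ask whether this loss is real.

\subsection{Motivation: Changing the norm}

Absolute minimality makes sense for any norm \cite{ACJ}, and leads to the Finsler infinity Laplacian. This is relevant even if one only cares about \eqref{eq:pde}. A stencil defines a polygon, and we shall see that the scheme approximates very accurately the extension for the norm having this polygon as its unit ball. For Oberman's stencil, that norm differs from the Euclidean one by $\xi\approx(h/\ve)^2$. So we need to know how the extension depends on the norm.

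Comparison with cones gives a fractional power of $\xi$, just as it gives a fractional power of $1/p$ for the approximation by $p$--harmonic functions \cite{Bu}. The perturbation is not a regular one: although the two norms are close, their second derivatives are not.

\subsection{Goals and organization}

We show that, in simply connected planar domains, the loss is at most logarithmic. Our main result, Theorem~\ref{thm:norm}, states that for H\"older data and any two norms at distance $\xi$ the extensions satisfy
\[
  \|u_1-u_0\|_{L^\infty(\Omega)}\lesssim\xi|\log\xi|^4 .
\]
As a consequence, the error of Oberman's scheme for $C^{0,\alpha}$ data is
\[
  \lesssim\ve^\alpha+(h/\ve)^2|\log h|^4 .
\]
We also prove the lower bound $\ve^\alpha+(h/\ve)^2$ for every stencil and every choice of weights. The sharp order of these methods is therefore $2\alpha/(2+\alpha)$, which is $2/3$ for Lipschitz data. To our knowledge no sharp rate was known for them.

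Section~\ref{sec:not} contains the assumptions and the scheme. Section~\ref{sec:disc} compares the discrete solution with the extension for the polygonal norm. It uses maxima over balls, as in Armstrong and Smart \cite{AS10,AS12}, and the perturbation argument of \cite{CGW,S}.

Section~\ref{sec:norm} proves the main result. We regularize the equation, deform one norm into the other, and represent the derivative along the deformation through the linearized diffusion. This is a probabilistic form of the adjoint method of Evans and Smart \cite{ES}; a related diffusion appears in \cite{PSSW}. In the gradient variables the problem is essentially a one dimensional heat equation. That observation goes back to Aronsson, and the hodograph transform is central to planar regularity theory \cite{IM,Br,X}. The main difficulty is that the gradient map may have arbitrarily many sheets. We show that the diffusion has to choose between sheets only logarithmically many times. The counting resembles the heavy path decomposition of a tree \cite{ST}, and the summation over scales is in the spirit of \cite{D}.

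Section~\ref{sec:rates} contains the rates and the lower bound. Section~\ref{sec:ext} lists some variants and states what is not covered.

\section{Notation and preliminaries}\label{sec:not}

The Euclidean norm is $|\cdot|$. We assume the following throughout.
\begin{enumerate}
  \item[\textbf{D}.1] The domain $\Omega\subset\R^2$ is bounded and simply connected.
  \item[\textbf{BC}.1] For some $\alpha\in(0,1]$ we have $|g(x)-g(y)|\le|x-y|^\alpha$ on $\overline\Omega$.
  \item[\textbf{N}.1] Every norm for which we solve the extension problem satisfies $|x|\le\|x\|\le2|x|$.
\end{enumerate}
No regularity of $\partial\Omega$ is required. Any norm satisfies \textbf{N}.1 after a linear change of variables. The letter $C$, and the constants implied by $\lesssim$ and $\approx$, depend only on $\alpha$ and on an upper bound for $\diam\Omega$. After subtracting a constant we may assume $|g|\lesssim1$.

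\subsection{The Finsler infinity Laplacian}

A function $u\in C(\Omega)$ is \emph{infinity harmonic for} $\|\cdot\|$ if it obeys comparison with cones: for all open $V\Subset\Omega$, $y\notin V$ and $c\ge0$, the functions $\pm u-c\|\cdot-y\|$ attain their maxima over $\overline V$ on $\partial V$. By \cite{ACJ}, this is equivalent to being absolutely minimizing for $\|\cdot\|$, and there is exactly one such $u\in C(\overline\Omega)$ with $u=g$ on $\partial\Omega$. We call it the \emph{extension of $g$ for $\|\cdot\|$}. For the Euclidean norm it is the solution of \eqref{eq:pde}.

Let $B_t(x)$ be the closed ball of the norm at hand, and set
\[
  u^t(x)=\max_{B_t(x)}u,\qquad u_t(x)=\min_{B_t(x)}u .
\]
Comparison with cones shows that these extrema are attained on $\partial B_t(x)$ and that, as long as $B_t(x)\subset\Omega$,
\begin{equation}\label{eq:convex}
  t\mapsto u^t(x)\ \text{is convex},\qquad t\mapsto u_t(x)\ \text{is concave}.
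\end{equation}
Since $d^\alpha\le t^\alpha+t^{\alpha-1}d$ for all $d\ge0$, it also gives
\begin{equation}\label{eq:bdry}
  |u(x)-g(y)|\le t^\alpha+t^{\alpha-1}\|x-y\|,\qquad x\in\overline\Omega,\ y\in\partial\Omega,\ t>0 .
\end{equation}

\subsection{The numerical method}

Let $0<h\le\ve$. A \emph{stencil} is a finite symmetric set $\St\subset h\mathbb Z^2\setminus\{0\}$ with an even weight $\ell:\St\to(0,\ve]$, such that the convex hull of $\{e/\ell(e):e\in\St\}$ is the unit ball of a norm $\|\cdot\|_\St$ satisfying \textbf{N}.1. Thus $|e|\le\|e\|_\St\le\ell(e)\le\ve$ for $e\in\St$. Moreover,
\begin{equation}\label{eq:step}
  \|z\|_\St\ge2\ve\quad\Longrightarrow\quad\|z-e\|_\St\le\|z\|_\St-\ell(e)\ \text{ for some }e\in\St .
\end{equation}
Indeed, $z=a_1e_1/\ell(e_1)+a_2e_2/\ell(e_2)$ with $e_i\in\St$, $a_1\ge a_2\ge0$ and $a_1+a_2=\|z\|_\St$. Hence $a_1\ge\ell(e_1)$, and we may take $e=e_1$.

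Define the slopes
\[
  S^+v(x)=\sup_{e\in\St}\frac{v(x+e)-v(x)}{\ell(e)},\qquad
  S^-v(x)=\sup_{e\in\St}\frac{v(x)-v(x+e)}{\ell(e)} .
\]
Let $\Nh=\Omega\cap h\mathbb Z^2$. As in \cite{LS}, the interior nodes $\Nh^I$ are those at distance greater than $2\ve$ from $\partial\Omega$. The method is to find $u_h:\Nh\to\R$ with
\begin{equation}\label{eq:scheme}
  S^+u_h=S^-u_h\ \text{ in }\Nh^I,\qquad u_h=g\ \text{ in }\Nh\setminus\Nh^I .
\end{equation}
Oberman's scheme is the case
\begin{equation}\label{eq:oberman}
  \St=\{e\in h\mathbb Z^2:0<|e|\le\ve\},\qquad\ell(e)=|e| .
\end{equation}

\section{The discrete problem}\label{sec:disc}

\subsection{Comparison}

We need a comparison principle both on the grid and in the continuum. In this subsection, therefore, $\St$ is any compact symmetric set, $\ell$ is continuous and even with $\ell_0=\min\ell>0$, and some $e_0\in\St$ satisfies $\ell(e_0)\le2|e_0|$. Let $\cI\subset\Omega$ be such that $\cI+\St\subset\Omega$, and put $\cB=(\cI+\St)\setminus\cI$.

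\begin{Theorem}[comparison]\label{thm:cp}
Let $v,w$ be bounded functions on $\cI\cup\cB$, with $v$ continuous and $|v|\lesssim1$. Suppose that, for some $\kappa\in[0,\ell_0/2]$,
\[
  S^+v\le S^-v,\qquad S^-w\le S^+w+\kappa\qquad\text{in }\cI .
\]
Then $\sup_\cI(w-v)\le\sup_\cB(w-v)+C(\kappa/\ell_0)^{1/3}$.
\end{Theorem}

\begin{proof}
Fix $\sigma\in(0,1]$ with $\sigma^3\ell_0>\kappa$. Consider the chains $x=x_0,\dots,x_n$, $n\ge0$, with steps in $\St$, that stop upon reaching $\cB$. Let $L_k$ be the total weight of the first $k$ steps, and set
\[
  \tilde v(x)=\inf_{\text{chains}}\ \max_k\big(v(x_k)+\sigma L_k\big).
\]
Then $\tilde v=v$ on $\cB$, and on $\cI$ we have
\[
  \tilde v(x)=\max\Big\{v(x),\ \inf_{e\in\St}\big(\tilde v(x+e)+\sigma\ell(e)\big)\Big\}.
\]
Consequently $\tilde v\ge v$, and in $\cI$ we have $S^-\tilde v\ge\sigma$ and $S^+\tilde v\le\max\{S^+v,\sigma\}$.

Along a chain of steepest descent for $v$ the slope does not decrease, because $S^+v\le S^-v$. If $S^-v(x)\ge\sigma$, such a chain reaches $\cB$ and $\tilde v=v$ along it, so that $S^-\tilde v(x)\ge S^-v(x)$. It follows that $S^+\tilde v\le S^-\tilde v$ everywhere in $\cI$. Next, starting from any point, take steps $e_0$ as long as $S^-v<\sigma$, and then descend. This chain shows that $\tilde v\le v+C\sigma$.

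Let $\bar v=\phi(\tilde v)$, where $\phi(t)=t-\sigma(t-\sup\tilde v)^2$. Then $|\bar v-v|\lesssim\sigma$, and
\[
  S^+\bar v\le\phi'(\tilde v)S^+\tilde v,\qquad S^-\bar v\ge\phi'(\tilde v)S^-\tilde v+\sigma^3\ell_0 .
\]
Hence $S^-\bar v-S^+\bar v\ge\sigma^3\ell_0>\kappa$. If $\sup_\cI(w-\bar v)>\sup_\cB(w-\bar v)$, this contradicts the hypothesis on $w$ at a point where the supremum is nearly attained. To conclude, let $\sigma\downarrow(\kappa/\ell_0)^{1/3}$.
\end{proof}

\subsection{Existence, uniqueness, and stability}

We return to stencils.

\begin{Lemma}[existence, uniqueness, stability]\label{lem:exist}
Problem \eqref{eq:scheme} has a unique solution. It satisfies \eqref{eq:bdry} for all $x\in\Nh$, with the norm $\|\cdot\|_\St$.
\end{Lemma}

\begin{proof}
Given the values at the neighbors of an interior node, exactly one value at the node makes $S^+=S^-$. It depends continuously on the neighboring values and lies within their range. Brouwer's theorem gives existence, and Theorem~\ref{thm:cp} with $\kappa=0$ gives uniqueness. For $y\in\partial\Omega$, by \eqref{eq:step}, the cone $v=\|\cdot-y\|_\St$ satisfies $S^+v\le1\le S^-v$ in $\Nh^I$. The estimate follows by comparison.
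\end{proof}

\subsection{Consistency}

Let $u_\St$ be the extension of $g$ for $\|\cdot\|_\St$. After taking maxima over balls, the scheme is exactly consistent with this function.

\begin{Lemma}[consistency]\label{lem:cons}
Let $u=u_\St$, $r=2\ve$ and $B_{2r}(x)\subset\Omega$. Then $S^-u^r(x)\le S^+u^r(x)$.
\end{Lemma}

\begin{proof}
Let $\sigma$ be the left derivative at $t=r$ of the convex function $t\mapsto u^t(x)$. For $e\in\St$,
\[
  u^r(x+e)\ge u^{r-\ell(e)}(x)\ge u^r(x)-\sigma\ell(e),
\]
so $S^-u^r(x)\le\sigma$.

Choose $y\in\partial B_r(x)$ with $u(y)=u^r(x)$. Let $z$ be the point of the segment $[x,y]$ at distance $t'$ from $y$. Then
\[
  u^{t'}(z)-u(z)\ge u^r(x)-u^{r-t'}(x)=t'(\sigma+o(1)),\qquad t'\downarrow0 .
\]
Apply \eqref{eq:convex} at $z$ and let $t'\downarrow0$. We obtain $u^t(y)\ge u(y)+\sigma t$ for $t\le r$. By \eqref{eq:step} there is $e\in\St$ with $B_{\ell(e)}(y)\subset B_r(x+e)$. Therefore $u^r(x+e)\ge u^r(x)+\sigma\ell(e)$, and $S^+u^r(x)\ge\sigma$.
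\end{proof}

\begin{Corollary}[polygonal norm]\label{cor:poly}
We have $\max_{\Nh}|u_h-u_\St|\lesssim\ve^\alpha$.
\end{Corollary}

\begin{proof}
Within distance $6\ve$ of $\partial\Omega$, both functions differ from $g$ by $\mathcal O(\ve^\alpha)$, by \eqref{eq:bdry} and Lemma~\ref{lem:exist}. Apply Theorem~\ref{thm:cp} to $w=(u_\St)^{2\ve}$ and $v=u_h$, on the nodes at distance greater than $4\ve$ from $\partial\Omega$. This gives $u_\St\le u_h+C\ve^\alpha$. The other inequality follows by changing signs.
\end{proof}

\section{Dependence on the norm}\label{sec:norm}

\begin{Theorem}[dependence on the norm]\label{thm:norm}
Let $\xi\in(0,\frac12]$, and let two norms satisfy $\big|\|x\|_1-\|x\|_0\big|\le\xi|x|$ for all $x$. Then the corresponding extensions $u_0,u_1$ of $g$ satisfy
\[
  \|u_1-u_0\|_{L^\infty(\Omega)}\lesssim\xi|\log\xi|^4 .
\]
\end{Theorem}

The proof takes up this section. We may assume that $\xi$ is small, and we set
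\[
  \Lambda=|\log\xi|,\qquad r=\xi^{1/\alpha}.
\]

\subsection{Regularization}

Tile the plane with regular hexagons of diameter $r$, and keep the closed tiles contained in $\Omega$. By \textbf{D}.1, each component of their union is bounded by a single Jordan polygon. Smooth these polygons from the inside. We obtain an open set $\Omega'\Subset\Omega$ whose components are smooth Jordan domains. Its boundary has length and curvature $\lesssim1/r$, and has exterior tangent discs of radius $\approx r$. All points of $\Omega\setminus\Omega'$ are within distance $2r$ of $\partial\Omega$, so $|u_i-g|\lesssim\xi$ there by \eqref{eq:bdry}. From now on $\Omega'$ denotes one component. Extend $g$ to $\R^2$ with the same H\"older seminorm, and let $g_r$ be its mollification at scale $r$.

For $i=0,1$, take the dual norm of $\|\cdot\|_i$, average it smoothly over rotations by angles at most $\xi^3r^2$, and add $\xi^3r^2|\cdot|$. This produces a smooth norm $F_i$, which differs from the dual norm by a factor $1+\mathcal O(\xi^3r^2)$. For $\lambda\in[0,1]$ let
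\[
  F=(1-\lambda)F_0+\lambda F_1,\qquad\text{so that}\quad |P|/3\le F(P)\le2|P| .
\]
A dot denotes $\partial_\lambda$. We write $\dot F=bF$. The function $b$ is homogeneous of degree zero, and
\begin{equation}\label{eq:b}
  |b|\lesssim\xi .
\end{equation}

For fixed $\lambda$, parametrize $\{F=1\}$ by a periodic function $\omega(\theta)$ with $\det(\omega,\omega')=1$. Then
\[
  \omega''=-\rho\,\omega,\qquad\rho=\De^2F(\omega)[\omega',\omega']=\det(\omega',\omega'')>0 .
\]
The variable $\theta$ ranges over a circle $\T$, whose length is twice the area of $\{F\le1\}$. Since $\De F(\omega)$ is $\omega'$ turned by a right angle, $\int_\T\rho\dd\theta$ is twice the area of the dual unit ball. Both numbers are $\approx1$. We use the coordinates
\[
  P=e^s\omega(\theta),\qquad s=\log F(P),
\]
and regard $b$ as a function of $\theta$. By construction there is $K_0=\xi^{-C}$ which bounds $\rho$, $1/\rho$, $|b'|$, $|b''|$, and the derivatives of $F$ and $\dot F$ up to order three on the unit circle.

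Let $T_0$ be the largest power of $\frac12$ with $T_0\le r^4K_0^{-6}$, and put
\[
  \delta=T_0^4,\qquad K=\delta^{-2},\qquad\eta=\delta^n .
\]
The integer $n\ge1$ will be fixed in Lemma~\ref{lem:small}, and the exponents in bounds of the form $K^C$ do not depend on it. Once it is fixed, the logarithms of all these parameters are $\mathcal O(\Lambda)$.

Take a smooth cutoff $\chi(|P|/\eta)$ which vanishes for $|P|\le\eta$ and equals one for $|P|\ge2\eta$. Define
\[
  A(P)=\chi\big(\De F\otimes\De F+\delta F\De^2F\big)+(1-\chi)I .
\]
The eigenvalues of $A$ lie in $[1/K,K]$. Also $|\dot A|\le K$ and $|\De A|\le K/(|P|+\eta)$. The regularized problem is
\begin{equation}\label{eq:reg}
  A(\De w):\De^2w=0\ \text{ in }\Omega',\qquad w=g_r\ \text{ on }\partial\Omega' .
\end{equation}
Where $|\De w|\ge2\eta$, this is the Finsler $p$--Laplace equation with $p=1+1/\delta$.

\begin{Lemma}[regularized problem]\label{lem:reg}
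Problem \eqref{eq:reg} has a unique solution $w=w_\lambda\in C^\infty(\overline{\Omega'})$, which is continuously differentiable in $\lambda$. It satisfies
\[
  |w|\lesssim1,\qquad|\De w|\le K^C,\qquad\int_{\Omega'}|\det\De^2w|\dd x\le K^C .
\]
In addition, $|w_i-u_i|\lesssim\xi$ in $\Omega'$ for $i=0,1$.
\end{Lemma}

\begin{proof}
The maximum principle bounds $w$. Regard \eqref{eq:reg} as a linear equation. Given a boundary point, let $d$ be the distance to the exterior tangent disc, and let $\nu=CK^2/r$. The functions $g_r\pm C(1-e^{-\nu d})$ are barriers on $\{d<\nu^{-1}\}$. So $|\De w|\lesssim\nu$ on $\partial\Omega'$, and in $\Omega'$ by the maximum principle for the derivatives. Existence and uniqueness now follow from \cite[Theorems 13.8 and 10.1]{GT}, and smoothness from Schauder theory. The linearization has no zero order term, so the implicit function theorem gives differentiability in $\lambda$.

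The equation implies $\det\De^2w\le0$. By Stokes' theorem, $2\int_{\Omega'}\det\De^2w=\oint(w_{x_1}\mathrm dw_{x_2}-w_{x_2}\mathrm dw_{x_1})$. Split $\De w$ into its normal and tangential parts, and integrate by parts along the boundary. If $\varkappa$ is the curvature and $\ddot g$ the second derivative of $g_r$ with respect to arc length, we get
\[
  \int_{\Omega'}|\det\De^2w|\dd x\le\oint\big(|\De w||\ddot g|+|\varkappa||\De w|^2\big)\le K^C .
\]

Let $\lambda=i$, and let $F^\circ$ be the dual norm of $F$. Differentiating the identity $\De F(\De F^\circ(x))=x/F^\circ(x)$, one finds that $\pm cF^\circ(x-y)^{1-\delta}$ solves the equation for $x\in\Omega'\setminus\{y\}$, whenever $c\ge C\eta$. We compare with these functions twice.

First, take $y\in\partial\Omega'$ and $c=Cr^{\alpha-1}$. This gives $|w-g|\lesssim\xi$ within distance $3r$ of $\partial\Omega'$. The same holds for $u_i$ by \eqref{eq:bdry}.

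Second, let $\cI=\{y\in\Omega':\dist(y,\partial\Omega')>2r\}$, and take balls with respect to $\|\cdot\|_i$. For $y\in\cI$, compare on the largest $F^\circ$--ball centered at $y$ and contained in $B_{2r}(y)$, with its center removed. Since $\delta,\eta\le\xi^3r^2$, we obtain
\[
  w^r(y)-w(y)\le\tfrac12\big(w^{2r}(y)-w(y)\big)+C\xi^3r^2 .
\]
Now let $\St=B_r(0)$ and $\ell\equiv r$. Because $rS^-w^r\le w^r-w$ and $rS^+w^r=w^{2r}-w^r$, we have $S^-w^r\le S^+w^r+C\xi^3r$ in $\cI$. In the same way, \eqref{eq:convex} shows that $v=(u_i)_r$ satisfies $S^+v\le S^-v$. Theorem~\ref{thm:cp} yields $w\le u_i+C\xi$. The other inequality is symmetric.
\end{proof}

It remains to prove that, for every $\lambda$,
\begin{equation}\label{eq:goal}
  |\dot w|\lesssim\xi\Lambda^4\quad\text{in }\Omega' .
\end{equation}

\subsection{The linearized problem}

Fix $\lambda$. If $w$ is affine then $\dot w=0$, so we assume it is not. Write $P=\De w$, $\bM=\De^2w$ and $J=-\det\bM$, and evaluate $A$, $F$, $\theta$, $s$ at $P$. The linearized operator is
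\[
  L\phi=A:\De^2\phi+\sum_k(\partial_{P_k}A:\bM)\,\phi_{x_k}.
\]
It annihilates the components of $P$, and $L\dot w=-\dot A:\bM$.

\begin{Lemma}[hodograph]\label{lem:hodo}
We have $|\bM|^2\le K^CJ$, and the zeros of $J$ in $\Omega'$ are isolated. Where $|P|>2\eta$ and $J>0$, the pair $(\theta,s)$ is a local coordinate system. There, with $m=\rho F^{-2}J$, we have $m\dd x=\rho\dd\theta\dd s$ and
\begin{gather}
  L=m\cL,\qquad\cL=\rho^{-1}\partial_\theta^2+(1-\delta)\partial_s+\delta\partial_s^2,\label{eq:L}\\
  Lw=0,\qquad\dot A:\bM=m\rho^{-1}\big(2b'w_\theta-\delta b''w_s\big).\label{eq:source}
\end{gather}
\end{Lemma}

\begin{proof}
The matrix $A\bM$ has trace zero, so the Cayley--Hamilton theorem gives $\bM A\bM=J\cof A$. This implies the bound on $\bM$, and also
\begin{equation}\label{eq:chain}
  L\big(\phi(P)\big)=\De^2\phi:\bM A\bM=J\cof A:\De^2\phi .
\end{equation}
The function $w_{x_1}$ solves $Lw_{x_1}=0$. It is not constant, since otherwise $J\equiv0$ and $w$ is affine. By the Hartman--Wintner theorem \cite{HW}, a nonconstant solution of a planar linear elliptic equation with smooth coefficients and no zero order term has isolated critical points. Hence the zeros of $J$ are isolated.

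Let $|P|>2\eta$ and $Q=\partial_\theta P$. Then $\det(P,Q)=F^2$, which gives the formula for $m\dd x$. For any symmetric matrix $B$,
\[
  F^4\cof B=B[Q,Q]\,P\otimes P-B[P,Q]\,(P\otimes Q+Q\otimes P)+B[P,P]\,Q\otimes Q .
\]
Also $\De^2\phi[P,P]=\phi_{ss}-\phi_s$ and $\De^2\phi[Q,Q]=\phi_{\theta\theta}+\rho\phi_s$. Apply these formulas to $F=e^s$ and $\dot F=e^sb(\theta)$, whose Hessians annihilate $P$. The entries $[P,P]$, $[P,Q]$, $[Q,Q]$ turn out to be
\[
  F^2(1,\,0,\,\delta\rho)\ \text{ for }A,\qquad F^2(0,\,b',\,\delta b'')\ \text{ for }\dot A-2bA .
\]
The first triple and \eqref{eq:chain} give \eqref{eq:L}. Next, $B:\bM=-J\cof B:\bM^{-1}$, while $w_s=\bM^{-1}[P,P]$ and $w_\theta=\bM^{-1}[P,Q]$. Since $A:\bM=0$, the second triple gives the formula for $\dot A:\bM$. Finally, $Lw=0$ because $A$ is homogeneous of degree zero in this region.
\end{proof}

Let $X$ be the diffusion with generator $L$, stopped at $\partial\Omega'$, and denote its time variable by $\varsigma$. Then
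\begin{equation}\label{eq:rep}
  \dot w(x)=\E_x\int(\dot A:\bM)(X)\dd\varsigma .
\end{equation}
Where $|P|>2\eta$ we also use the clock $\mathrm dt=m\dd\varsigma$, which is strictly increasing. By \eqref{eq:L}, in this clock $(\theta,s)$ has generator $\cL$. Thus $\theta$ is a martingale diffusion with generator $\cA=\rho^{-1}\partial_\theta^2$, and $s$ is an independent Brownian motion with drift $1-\delta$ and variance $2\delta t$.

\begin{Lemma}[small slopes]\label{lem:small}
The integer $n$ can be chosen, depending only on $\alpha$ and $\diam\Omega$, so that for all $x\in\Omega'$
\[
  \E_x\int\one_{\{F\ge20\eta\}}\dd t\lesssim\Lambda,\qquad
  \E_x\int\one_{\{F\le40\eta\}}|\dot A:\bM|\dd\varsigma\lesssim\xi .
\]
\end{Lemma}

\begin{proof}
Let $\phi(s)$ be smooth and convex, constant for $F\le10\eta$, and of slope one for $F\ge20\eta$. Then $L\phi\ge(1-\delta)m\one_{\{F\ge20\eta\}}$. By the gradient bound, the first expectation is $\lesssim\log(K/\eta)\lesssim n\Lambda$.

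Put $R=|\bM|^2/(|P|+\eta)^2$. We have $R\le K^Cm$ where $F\ge20\eta$. Let $\zeta$ be a fixed smooth radial function, equal to $|z|^2$ for $|z|\le200$ and constant for $|z|\ge400$. By \eqref{eq:chain},
\[
  L\big(\zeta(P/\eta)\big)\ge K^{-1}R\one_{\{F\le40\eta\}}-K^CR\one_{\{F\ge20\eta\}} .
\]
Therefore $\E_x\int R\dd\varsigma\le K^Cn\Lambda$. Since $L|\cdot-x|^2\ge K^{-1}-K^CR$, also $\E_x\int\mathrm d\varsigma\le K^Cn\Lambda$. Where $F\le40\eta$ we have $|\dot A:\bM|\le K^C\eta(1+R)$. The second expectation is thus at most $K^C\delta^nn\Lambda$, and we take $n$ large.
\end{proof}

\subsection{A one dimensional estimate}

Let $\cP_t$ be the semigroup generated by $\cA$ on $\T$. It is symmetric with respect to $\mathrm d\mu=\rho\dd\theta$, and we denote its kernel by $k_t$. The length and the mass of $\T$ are $\approx1$, so $\|v\|_\infty^2\lesssim\int v^2\dd\mu+\int|v'|^2\dd\theta$. The spectral theorem then gives
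\begin{equation}\label{eq:kernel}
  k_t\lesssim1+1/t .
\end{equation}
Introduce the martingale
\[
  N_t=\int_0^tb'(\theta)\dd\theta,\qquad\mathrm d[N]\le2K_0^3\dd t .
\]
It is in general much larger than $\xi$. However, its correlation with a function of the position at a later time is of order $\xi$, up to a logarithm.

\begin{Lemma}[decorrelation]\label{lem:1d}
Let $T\in[T_0,1]$, and let $f$ be a Borel function on $\T$ with $|f|\lesssim1$. For every starting point,
\[
  \big|\E[f(\theta_{2T})N_T]\big|\lesssim\xi\Lambda\big(\E|f(\theta_{2T})|+T_0\big).
\]
\end{Lemma}

\begin{proof}
We treat the positive and negative parts of $f$ separately. Since $\E N_T=0$, we may also add $T_0$ to $f$. So assume $T_0\le f\lesssim1$, and let $t_0=T_0^3$.

Given $x\in\T$ and $t_1\in[T,2T]$, put $k=k_t(x,\cdot)$, $v=\cP_{t_1-t}f$ and $p=\cP_{t_1}f(x)$. For all $t\in(0,t_1)$ we have $\int kv\dd\mu=p$ and
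\[
  \frac{\mathrm d}{\mathrm dt}\int kv\log v\dd\mu=\int k\frac{|v'|^2}v\dd\theta,\qquad
  \frac{\mathrm d}{\mathrm dt}\int kv\log k\dd\mu=-\int v\frac{|k'|^2}k\dd\theta .
\]
Now $|\log v|\lesssim\Lambda$, and $\log k_{t_0}\lesssim\Lambda$ by \eqref{eq:kernel}. At $t=t_1$, Jensen's inequality gives
\[
  -\int kf\log k\dd\mu\le p\log\Big(\frac1p\int f\dd\mu\Big)\lesssim\Lambda p .
\]
Integrate both identities over $(t_0,t_1)$ and apply the Cauchy--Schwarz inequality. The result is
\begin{equation}\label{eq:fisher}
  \int_{t_0}^{t_1}\!\int|k'v'|\dd\theta\dd t\lesssim\Lambda p .
\end{equation}
For each $t$ we have $\cA\cP_{t_1}f(x)=-\int k'v'\dd\theta$. Averaging in $t$ gives the pointwise bound
\begin{equation}\label{eq:liyau}
  |\cA\cP_{t_1}f|\lesssim\Lambda T^{-1}\cP_{t_1}f,\qquad t_1\in[T,2T].
\end{equation}

Take now $t_1=2T$, and let $x$ be the starting point. By It\^o's formula and integration by parts,
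\[
  \E\big[f(\theta_{2T})(N_T-N_{t_0})\big]=2\int_{t_0}^T\!\int kb'v'\dd\theta\dd t
  =-2\int_{t_0}^T\Big(\int bk'v'\dd\theta+\int bk\,\cA v\dd\mu\Big)\dd t .
\]
This is $\mathcal O(\xi\Lambda p)$ by \eqref{eq:b}, \eqref{eq:fisher} and \eqref{eq:liyau}. Finally, $\E|N_{t_0}|\le(2K_0^3t_0)^{1/2}\lesssim\xi T_0$.
\end{proof}

\subsection{The sheets of the gradient map}

Lemma~\ref{lem:1d} does not apply directly to $w(X_t)$, because $X_t$ is not a function of $(\theta_t,s_t)$. We now show that, on most time intervals, it nearly is.

Let $x_0\in\Omega'$, and suppose that $P_0=\De w(x_0)$ satisfies $F(P_0)=e^{s_0}\ge40\eta$. Consider the convex set
\begin{equation}\label{eq:C}
  \cC=\big\{P:\ F(P)<2F(P_0),\ \ \De F(P_0)\cdot P>F(P_0)/2\big\}.
\end{equation}
On $\cC$ we have $|s-s_0|<\log2$, and $\theta$ ranges over a proper arc of $\T$. Let $U\Subset\Omega'$ be a smooth Jordan domain with $x_0\in U$ and $\De w(\overline U)\subset\cC$. We write $Y=(\theta,s)$, and let $m$ also denote the measure $m\dd x$. By Lemma~\ref{lem:reg}, $m(U)\le K^C\eta^{-2}$.

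Run $X$ from $x_0$ in the clock $t$, and let $\tau$ be its exit time from $U$. Set $Y_t=Y(X_t)$ for $t\le\tau$, and continue $Y_t$ after $\tau$, using independent noise, as a diffusion with generator $\cL$. It is then a Markov process for the full filtration $(\cF_t)$. By \eqref{eq:source},
\[
  Z_t=w(X_{t\wedge\tau})
\]
is a bounded martingale. We call a random variable \emph{$(a,t)$--simple} if it is measurable with respect to $\cF_a\vee\sigma(Y_t)$.

\begin{Lemma}[few changes of sheet]\label{lem:sheets}
Let $T\in[T_0,1]$ be a power of $\frac12$. For each dyadic interval $I=[a,a+T]\subset[0,1]$ there are a time $t_I\in[a+3T,a+4T]$ and an $(a,t_I)$--simple random variable $\Xi_I$, with $|\Xi_I|\lesssim1$, such that
\[
  \sum_{|I|=T}\pi_I\lesssim\Lambda,\qquad\text{where }\ \pi_I=\E|Z_{t_I}-\Xi_I| .
\]
\end{Lemma}

\begin{proof}
\emph{Step 1: Branches.}
Call a level $c>s_0$ \emph{regular} if it is not a critical value of $s|_{\partial U}$, and is not the value of $s$ at one of the finitely many zeros of $J$ in $\overline U$. The regular levels form an open set of full measure. Along a regular level curve $\theta$ is strictly monotone. So $\{s=c\}$ has no closed components. It consists of finitely many disjoint crosscuts of $U$, and $Y$ is injective on each of them.

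Let $D_c$ be the component of $U\cap\{s<c\}$ that contains $x_0$. The components of $U\setminus\overline{D_c}$ will be called the \emph{branches at level $c$}. Since $U$ is a Jordan domain, the boundary in $U$ of each branch is a \emph{single} crosscut. If $c<c'$, every branch at level $c'$ lies in a branch at level $c$.

For $j\ge1$ choose a regular level $c_j$ within $T/100$ of $s_0+(1-\delta)jT$. Let $\cE$ be the event that
\begin{equation}\label{eq:E}
  |s_t-s_0-(1-\delta)t|\le T_0/100
\end{equation}
for all $t\le5$. By Doob's inequality $\Prob(\cE^c)\lesssim\delta/T_0^2=T_0^2$. On $\cE$ we have $\tau<1$.

Put $V_j=U$ for $j\le0$. For $j\ge1$, if $\tau>(j+1)T$ and $s_{(j+1)T}>c_j$, let $V_j$ be the branch at level $c_j$ that contains $X_{(j+1)T}$. On $\cE$ the path stays above the level $c_j$ from time $(j+1)T$ until time $\tau$, and so it stays in $V_j$. Hence, on $\cE$, the sets $V_j$ decrease for as long as they are defined.

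\emph{Step 2: The path usually enters the heaviest branch.}
For $0\le j<1/T$, let $H_j\in\cF_{jT}$ be the event that $\tau>jT$ and \eqref{eq:E} holds up to time $jT$. On $H_j$, let $V_j^*$ be a branch of largest $m$--measure among the branches at level $c_{j+4}$ contained in $V_{j-1}$. Ties are broken by a fixed rule, and $V_j^*=\emptyset$ if there is no such branch. This set is determined by $\cF_{jT}$. We claim that
\begin{equation}\label{eq:count}
  \sum_j\Prob(B_j)\lesssim\Lambda,\qquad\text{where }\ B_j=H_j\cap\{X_\tau\notin\overline{V_j^*}\}.
\end{equation}

By \eqref{eq:kernel}, the transition density of $Y$ over time $T$, with respect to $\rho\dd\theta\dd s$, is $\lesssim T^{-1}(\delta T)^{-1/2}\le1/\delta$. On $\cE\cap\{\tau>(i+2)T\}$ we have $Y_{(i+2)T}\in Y(V_i)$, and $V_i$ is determined by $\cF_{(i+1)T}$. Therefore
\[
  \Prob\big(\cE,\ \tau>(i+2)T,\ m(V_i)<\delta^2\big)\lesssim\delta,\qquad i\ge1 .
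\]
These events, together with $\cE^c$, contribute $\mathcal O(1)$ to the sum in \eqref{eq:count}.

Consider a path outside all of them. At most seven indices $j$ satisfy $jT<\tau\le(j+6)T$. If $B_j$ occurs for any other index, then $V_{j+4}$ and $V_j^*$ are distinct branches in $V_{j-1}$, and so
\[
  \delta^2\le m(V_{j+4})\le\tfrac12m(V_{j-1}).
\]
The sequence $m(V_i)$ decreases from $m(U)\le K^C\eta^{-2}$. Hence there are $\mathcal O(\Lambda)$ such indices, and \eqref{eq:count} follows.

\emph{Step 3: A branch is reached along a single sheet.}
Condition on $\cF_{jT}$, and assume that $H_j$ holds and $V_j^*\ne\emptyset$. Write $x=X_{jT}$, $c^-=c_{j+3}$ and $c^+=c_{j+4}$. For each regular $c\in(c^-,c^+)$, let $W_c$ be the branch at level $c$ containing $V_j^*$, and let $\gamma_c$ be the crosscut that bounds it. Define
\[
  \Sigma_j=\bigcup_c\gamma_c,\qquad\psi=\int_{c^-}^{c^+}\one_{W_c}\dd c .
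\]
The set $\Sigma_j$ contains at most one crosscut at each level, so $Y$ is injective on $\Sigma_j$.

The values of $\psi$ at the ends of a curve differ by at most the oscillation of $s$ along it. So $\psi$ is Lipschitz on $\overline U$. It is nonnegative, equals $c^+-c^-$ on $\overline{V_j^*}$, and vanishes on $D_{c^-}$, which contains $x$. On each interval of regular levels $\gamma_c$ moves continuously. Consequently $\Sigma_j$ is open, $\psi-s$ is locally constant in $\Sigma_j$, and $\psi$ is locally constant near all other points of regular levels. That is, $\mathrm d\psi=\one_{\Sigma_j}\,\mathrm ds$ almost everywhere.

Let $G$ be the Green function of $L$ in $U$ with pole $x$. Then $G\dd m$ is the expected occupation measure, in the clock $t$, of the process started at $x$. For every Lipschitz function $\phi$ on $\overline U$ which is constant near $x$,
\begin{equation}\label{eq:green}
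  \phi(x)-\E_x\phi(X_\tau)=\int_U\big(\rho^{-1}G_\theta\phi_\theta+\delta G_s\phi_s-(1-\delta)G\phi_s\big)\dd m .
\end{equation}
For smooth $\phi$, this is Dynkin's formula followed by integration by parts in \eqref{eq:L}. The zeros of $J$ cause no trouble. They have zero capacity, and in the original variables the right hand side has bounded coefficients: its principal part is $A[\De G,\De\phi]\dd x$, and $\phi_s\dd m=\pm\rho\,\mathrm d\phi\wedge\mathrm d\theta$. The Lipschitz case follows by approximation.

Comparing occupation times of sets on which $Y$ is injective, we see that $G$ is bounded by the Green function of $\cL$ on $\T\times\R$. Let $q_t$ be the density of the increment of $s$ over time $t$. For $z>0$,
\begin{equation}\label{eq:bm}
  \int_0^\infty q_t(z)\dd t=\frac1{1-\delta},\qquad\int_0^\infty\frac ztq_t(z)\dd t=1,
\end{equation}
the second integrand being the first passage density. Since $c^--s(x)\ge T$, it follows from \eqref{eq:kernel} that $G<\kappa:=C/T$ on $\Sigma_j$.

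Take $\phi=\min\{G,\kappa\}$ in \eqref{eq:green}. The first order term vanishes by Stokes' theorem, because $\rho\dd\theta$ is closed. We obtain $\delta\int_{\Sigma_j}G_s^2\dd m\le\kappa$. By injectivity $m(\Sigma_j)\lesssim T$, and so
\[
  \delta\int_{\Sigma_j}|G_s|\dd m\lesssim\sqrt\delta .
\]
Now take $\phi=\psi$ in \eqref{eq:green}. This gives
\begin{equation}\label{eq:flux}
  (c^+-c^-)\,\Prob_x\big(X_\tau\in\overline{V_j^*}\big)\le(1-\delta)\int_{\Sigma_j}G\dd m+C\sqrt\delta .
\end{equation}

\emph{Step 4: Conclusion.}
Set $\Sigma_j=\emptyset$ in the cases not covered by Step 3, and note that \eqref{eq:flux} is trivial if $V_j^*=\emptyset$. Let $O_j(t)$ be the event that $t<\tau$ and $X_t\in\Sigma_j$. On $H_j$, by \eqref{eq:bm}, the expected time that $s$ spends in $(c^-,c^+)$ after time $jT$ is $(c^+-c^-)/(1-\delta)$. Subtracting the time spent in $\Sigma_j$, and using \eqref{eq:flux}, we get
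\[
  \int_{jT}^\infty\Prob\big(H_j,\ c^-<s_t<c^+,\ O_j(t)^c\big)\dd t\lesssim T\,\Prob(B_j)+\sqrt\delta .
\]
On $\cE$ we have $c^-<s_t<c^+$ throughout the middle half of $[(j+3)T,(j+4)T]$. So, for $I=[jT,(j+1)T]$, that middle half contains a deterministic time $t_I$ with
\begin{equation}\label{eq:goodtime}
  \Prob\big(\tau>jT,\ O_j(t_I)^c\big)\lesssim\Prob(B_j)+\sqrt\delta/T+\Prob(\cE^c)\lesssim\Prob(B_j)+T .
\end{equation}
If $\tau\le jT$, put $\Xi_I=Z_{jT}$. Otherwise, let $\Xi_I$ be the value of $w$ at the unique point of $\Sigma_j$ that $Y$ maps to $Y_{t_I}$, or zero if there is no such point. This variable is $(jT,t_I)$--simple, and it equals $Z_{t_I}$ outside the event in \eqref{eq:goodtime}. Summing over $j$ and using \eqref{eq:count} completes the proof.
\end{proof}

\subsection{Summation over scales}

\begin{Lemma}[local estimate]\label{lem:local}
With $x_0$, $U$ and $\tau$ as above,
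\[
  \Big|\E_{x_0}\int_0^{\tau\wedge1}\rho^{-1}\big(2b'w_\theta-\delta b''w_s\big)\dd t\Big|\lesssim\xi\Lambda^3 .
\]
\end{Lemma}

\begin{proof}
Before time $\tau$ we have
\[
  \mathrm d[Z]=2\big(\rho^{-1}w_\theta^2+\delta w_s^2\big)\dd t,\qquad\mathrm d[Z,N]=2\rho^{-1}b'w_\theta\dd t .
\]
Since $Z$ is bounded, the term containing $b''$ is $\mathcal O(K_0^2\sqrt\delta)=\mathcal O(\xi)$. The other term equals $\E[Z_\infty N_1]$.

Let $N_I$ be the increment of $N$ over a dyadic interval $I$, and let $\hat I$ be the parent of $I$. Telescoping,
\begin{equation}\label{eq:tele}
  \E[Z_\infty N_1]=\E[\Xi_{[0,1]}N_1]+\sum_{T_0\le|I|<1}\E\big[(\Xi_I-\Xi_{\hat I})N_I\big]+\sum_{|I|=T_0}\E\big[(Z_{t_I}-\Xi_I)N_I\big].
\end{equation}

Consider a term of the first sum, with $I=[a,a+T]$. Both $t_I$ and $t_{\hat I}$ exceed $a+2T$. By the Markov property of $Y$, the variable
\[
  f_I=\E[\Xi_I-\Xi_{\hat I}\mid\cF_{a+2T}]
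\]
is $(a,a+2T)$--simple. Since $Z$ is a martingale, $\E|f_I|\le\pi_I+\pi_{\hat I}$. Given $\cF_a$, the future of $\theta$ is independent of that of $s$. We may therefore condition on $\cF_a$ and on $s_{a+2T}$, and apply Lemma~\ref{lem:1d}:
\[
  \big|\E[(\Xi_I-\Xi_{\hat I})N_I]\big|=\big|\E[f_IN_I]\big|\lesssim\xi\Lambda(\pi_I+\pi_{\hat I}+T_0).
\]
There are $\mathcal O(\Lambda)$ scales, so by Lemma~\ref{lem:sheets} the first sum is $\mathcal O(\xi\Lambda^3)$. The first term of \eqref{eq:tele} is $\mathcal O(\xi\Lambda)$, again by Lemma~\ref{lem:1d}.

In the last sum we use $|N_I|\le\xi+\xi^{-3}N_I^4$ and $\E N_I^4\lesssim K_0^6T_0^2$. It is thus bounded by
\[
  \xi\sum_{|I|=T_0}\pi_I+C\xi^{-3}K_0^6T_0\lesssim\xi\Lambda .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
We divide the path in \eqref{eq:rep} into stages. Wait until $F\ge40\eta$, and call the position at that moment $x_0$. Let $U_0$ be the component of $\{x\in\Omega':\De w(x)\in\cC\}$ containing $x_0$, with $\cC$ as in \eqref{eq:C}. A stage begins at $x_0$. It ends when the path leaves $U_0$ or the clock $t$ has advanced by one, whichever happens first. Then repeat, until the path reaches $\partial\Omega'$. By Lemma~\ref{lem:small}, the waiting periods contribute $\mathcal O(\xi)$ to \eqref{eq:rep}.

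The set $U_0$ is simply connected. Indeed, the interior of a Jordan curve $\Gamma\subset U_0$ lies in $\Omega'$. By the maximum principle for the directional derivatives of $w$, its image under $\De w$ lies in the convex hull of $\De w(\Gamma)$, and hence in $\cC$. We can therefore exhaust $U_0$ by smooth Jordan domains. By \eqref{eq:source}, Lemma~\ref{lem:local} and dominated convergence, the expected contribution of a stage, given the past, is $\mathcal O(\xi\Lambda^3)$.

It remains to count the stages. The function
\[
  \phi(P)=\frac{F(P)-\De F(P_0)\cdot P}{F(P_0)}+(s-s_0)^2
\]
is nonnegative, vanishes at $P_0$, and is $\gtrsim1$ on $\partial\cC$. Since $\cL F=F$ and $\cL$ annihilates linear functions of $P$, we have $\cL\phi\le4$ in $\cC$. Hence the probability that a stage ends inside $\Omega'$ is at most a constant times its expected duration in the clock $t$. Every stage but the last ends inside $\Omega'$, and $F\ge20\eta$ during all of them. By Lemma~\ref{lem:small}, the expected number of stages is $\mathcal O(\Lambda)$.

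This proves \eqref{eq:goal}. Integrating in $\lambda$ and using Lemma~\ref{lem:reg} finishes the proof.
\end{proof}

\section{Rates of convergence}\label{sec:rates}

\subsection{Upper bounds}

\begin{Theorem}[error estimate]\label{thm:error}
Let $u$ be the extension of $g$ for a norm $\|\cdot\|$, and let $u_h$ solve \eqref{eq:scheme}. If $\xi\in(0,\frac12]$ and $\big|\|x\|_\St-\|x\|\big|\le\xi|x|$ for all $x$, then
\[
  \max_{\Nh}|u-u_h|\lesssim\ve^\alpha+\xi|\log\xi|^4 .
\]
\end{Theorem}

\begin{proof}
Combine Corollary~\ref{cor:poly} and Theorem~\ref{thm:norm}.
\end{proof}

\begin{Corollary}[convergence rates]\label{cor:rates}
Let $u$ solve \eqref{eq:pde}, and let $u_h$ be computed with the stencil \eqref{eq:oberman}. If $\ve\le1$ and $h/\ve$ is small, then
\[
  \max_{\Nh}|u-u_h|\lesssim\ve^\alpha+\frac{h^2}{\ve^2}|\log h|^4 .
\]
With $\ve\approx(h^2|\log h|^4)^{1/(2+\alpha)}$ the error is $\lesssim(h^2|\log h|^4)^{\alpha/(2+\alpha)}$. For Lipschitz data this reads
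\[
  \max_{\Nh}|u-u_h|\lesssim h^{2/3}|\log h|^{4/3}.
\]
\end{Corollary}

\begin{proof}
Every point of length $\ve-h$ is within distance $h$ of $\St$. So the unit ball of $\|\cdot\|_\St$ is a polygon inscribed in the unit circle, with sides of length $\lesssim h/\ve$. We may take $\xi=C(h/\ve)^2$.
\end{proof}

\subsection{Lower bounds}

\begin{Theorem}[sharpness]\label{thm:lower}
Let $\Omega=(-1,1)^2$, $u(x)=|x-(-2,0)|$ and $g=u+\dist(\cdot,\partial\Omega)^\alpha$, so that $u$ solves \eqref{eq:pde}. If $\ve$ is small then, for every $h\le\ve$ and every stencil,
\[
  \max_{\Nh}|u-u_h|\gtrsim\ve^\alpha+\frac{h^2}{\ve^2}\gtrsim h^{\frac{2\alpha}{2+\alpha}} .
\]
The lower bound $h^2/\ve^2$ holds whatever values are imposed at the boundary nodes.
\end{Theorem}

This $g$ satisfies \textbf{BC}.1 after division by a constant.

\begin{proof}
Some boundary node lies at distance at least $\ve$ from $\partial\Omega$, which gives the term $\ve^\alpha$.

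Let $\beta=h/\ve$. No vector of $\St$ has a polar angle in $(0,\beta)$ modulo $\pi$. Use coordinates $y=(y_1,y_2)$ centered at $(-2,0)$ and rotated by the angle $\beta/4$. Then $u=|y|$, and each $e\in\St$ makes an angle $\beta_e\in[\beta/4,\pi/2]$ with the $y_1$--axis. For a small constant $c_1>0$ set
\[
  \phi=|y|-c_1\big(\beta^2(y_1-2)^2+y_2^2\big).
\]

Suppose that $|u-u_h|\le c_2\beta^2$ in $\Nh$, with $c_2$ much smaller than $c_1$. Let $x$ be a maximum point of $\phi-u_h$. There is a node within distance $h=\beta\ve$ of the point $y=(2,0)$. Comparing with it, we see that $|y_1-2|\le1/100$ and $|y_2|\le\beta/100$ at $x$. In particular $x\in\Nh^I$, and so
\[
  S^+\phi(x)\le S^+u_h(x)=S^-u_h(x)\le S^-\phi(x).
\]

On the segment $[x-e,x+e]$, the vector $y$ makes an angle at most $\beta_e/2$ with the $y_1$--axis. Hence the second derivative of $|y|$ in the direction $e/|e|$ is $\gtrsim\beta_e^2$ there, while that of the quadratic term is $\mathcal O(c_1\beta_e^2)$. If $c_1$ is small, $\phi$ is strictly convex on all these segments. Taking for $-e$ the step of steepest descent, we find $S^+\phi(x)>S^-\phi(x)$. This is a contradiction.
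\end{proof}

Take the stencil \eqref{eq:oberman}, keep $\beta=h/\ve$ fixed, and let $h\to0$. Then Theorem~\ref{thm:lower} and Corollary~\ref{cor:poly} give $\|u-u_\St\|_{L^\infty(\Omega)}\gtrsim\beta^2$, whereas the two norms differ by $\mathcal O(\beta^2)$. So the exponent of $\xi$ in Theorem~\ref{thm:norm} cannot be raised.

\section{Extensions and variations}\label{sec:ext}

\subsection{Symmetric Finsler norms}

Li and Salgado \cite[Section 5.3]{LS} give a convergent scheme for the Finsler infinity Laplacian, without a rate. Let $\|\cdot\|$ be of class $C^2$ away from the origin, with $|x|\le\|x\|\le\frac32|x|$. Take $\St=\{e\in h\mathbb Z^2:0<\|e\|\le\ve\}$ and $\ell(e)=\|e\|$. The polygon is inscribed in a $C^2$ curve, so $\xi=\mathcal O(h^2/\ve^2)$. Hence Corollary~\ref{cor:rates} holds for this norm, with constants that also depend on it. If the norm is not smooth, Theorem~\ref{thm:error} still applies with $\xi\lesssim h/\ve$.

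\subsection{Limitations}

We do not claim that the powers of the logarithm are optimal. The term $\ve^\alpha$ in Theorem~\ref{thm:lower} comes from imposing the data on a layer of width $\approx\ve$, so that theorem does not exclude a better order for a different treatment of the boundary.

The proof uses the linearity of the hodograph equation, and the fact that crosscuts disconnect the domain. It does not cover dimensions $d\ge3$, multiply connected domains, or nonzero right hand sides. It also requires a translation invariant stencil without interpolation. In particular, it does not determine the sharp rate of the two--scale method of \cite{LS} on unstructured meshes.

\begin{thebibliography}{99}

\bibitem{AS10} S.~N. Armstrong and C.~K. Smart, \emph{An easy proof of Jensen's theorem on the uniqueness of infinity harmonic functions}, Calc. Var. Partial Differential Equations \textbf{37} (2010), 381--384.

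\bibitem{AS12} S.~N. Armstrong and C.~K. Smart, \emph{A finite difference approach to the infinity Laplace equation and tug-of-war games}, Trans. Amer. Math. Soc. \textbf{364} (2012), 595--636.

\bibitem{A67} G.~Aronsson, \emph{Extension of functions satisfying Lipschitz conditions}, Ark. Mat. \textbf{6} (1967), 551--561.

\bibitem{ACJ} G.~Aronsson, M.~G. Crandall, and P.~Juutinen, \emph{A tour of the theory of absolutely minimizing functions}, Bull. Amer. Math. Soc. \textbf{41} (2004), 439--505.

\bibitem{Br} K.~K. Brustad, \emph{Infinity-harmonic functions in the plane: Regularity by injectivity}, arXiv:2606.08257.

\bibitem{Bu} L.~Bungert, \emph{The convergence rate of $p$-harmonic to infinity-harmonic functions}, arXiv:2302.08462.

\bibitem{BCR} L.~Bungert, J.~Calder, and T.~Roith, \emph{Uniform convergence rates for Lipschitz learning on graphs}, IMA J. Numer. Anal. \textbf{43} (2023), 2445--2495.

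\bibitem{CMS} V.~Caselles, J.-M. Morel, and C.~Sbert, \emph{An axiomatic approach to image interpolation}, IEEE Trans. Image Process. \textbf{7} (1998), 376--386.

\bibitem{CGW} M.~G. Crandall, G.~Gunnarsson, and P.~Wang, \emph{Uniqueness of $\infty$-harmonic functions and the eikonal equation}, Comm. Partial Differential Equations \textbf{32} (2007), 1587--1615.

\bibitem{D} J.~R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. \textbf{95} (1985), 21--31.

\bibitem{ES} L.~C. Evans and C.~K. Smart, \emph{Adjoint methods for the infinity Laplacian partial differential equation}, Arch. Ration. Mech. Anal. \textbf{201} (2011), 87--113.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, Berlin, 2001.

\bibitem{HW} P.~Hartman and A.~Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. \textbf{75} (1953), 449--476.

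\bibitem{IM} T.~Iwaniec and J.~J. Manfredi, \emph{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana \textbf{5} (1989), 1--19.

\bibitem{J} R.~Jensen, \emph{Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient}, Arch. Rational Mech. Anal. \textbf{123} (1993), 51--74.

\bibitem{LG} E.~Le~Gruyer, \emph{On absolutely minimizing Lipschitz extensions and PDE $\Delta_\infty(u)=0$}, NoDEA Nonlinear Differential Equations Appl. \textbf{14} (2007), 29--55.

\bibitem{LS} W.~Li and A.~J. Salgado, \emph{Convergent, with rates, methods for normalized infinity Laplace, and related, equations}, arXiv:2209.06109.

\bibitem{O} A.~M. Oberman, \emph{A convergent difference scheme for the infinity Laplacian: construction of absolutely minimizing Lipschitz extensions}, Math. Comp. \textbf{74} (2005), 1217--1230.

\bibitem{PSSW} Y.~Peres, O.~Schramm, S.~Sheffield, and D.~B. Wilson, \emph{Tug-of-war and the infinity Laplacian}, J. Amer. Math. Soc. \textbf{22} (2009), 167--210.

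\bibitem{ST} D.~D. Sleator and R.~E. Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci. \textbf{26} (1983), 362--391.

\bibitem{S} C.~K. Smart, \emph{On the infinity Laplacian and Hrushovski's fusion}, Ph.D. thesis, University of California, Berkeley, 2010.

\bibitem{X} K.~Xu, \emph{Infinity-harmonic functions and inverse mean curvature flow clusters}, arXiv:2607.06698.

\end{thebibliography}

\end{document}
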